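\documentclass{amsart}
\usepackage{amssymb,booktabs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rema}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathbb{T}_0}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}}

\title[Synchronous couplings outside planar obstacles]{Synchronous couplings outside planar obstacles:\\ ellipses and critical configurations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Two Brownian particles are driven by the same noise and reflected off finitely many smooth obstacles in the plane. We determine exactly when their distance tends to zero. It does so almost surely, unless the squared conjugate tangent extends to a bounded holomorphic function outside the obstacles. In that case the distance has lower limit $0$ and upper limit $\infty$. For a single obstacle, the exceptions are precisely the discs and the ellipses. This answers, in the negative, a question of Burdzy, Chen and Jones on the exterior of a disc. We also prove their conjecture on the Lyapunov exponent of an exterior domain. The proofs rely on quasi-modes and trial fluxes resembling those used for narrow escape problems.
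\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Two particles that receive the same random kicks keep a constant displacement until one of them meets a wall. One may ask whether repeated reflections eventually bring them together. This question has been studied in convex domains \cite{CLJ}, in polygonal and lip domains \cite{BC}, and in smooth bounded domains \cite{BCJ}. We treat the unbounded setting singled out in \cite[Section~2]{BCJ}, where the walls are obstacles in the plane. Section~\ref{sub:intro} states the problem, Section~\ref{sub:biblio} reviews earlier work, and Section~\ref{sub:outline} describes our results.

\subsection{Introduction to the synchronous coupling and its Lyapunov exponent}\label{sub:intro}
Let $K\subset\mathbb C$ be the union of $N\ge1$ disjoint closed Jordan domains with $C^4$ boundaries. Let $D=\mathbb C\setminus K$, and let $n$ be the unit normal pointing into $D$. Given a standard planar Brownian motion $B$ and $x,y\in\overline D$, the \emph{synchronous coupling} is the solution in $\overline D\times\overline D$ of
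\begin{equation}\label{eq:coupling}
X_t=x+B_t+\int_0^t n(X_s)\d L^X_s,\qquad Y_t=y+B_t+\int_0^t n(Y_s)\d L^Y_s ,
\end{equation}
where $L^X$ and $L^Y$ are the boundary local times. We write $Z=X-Y$.

Burdzy, Chen and Jones \cite{BCJ} associate with $D$ the Lyapunov exponent
\begin{equation}\label{eq:Lambda}
\Lambda(D)=\int_{\partial D}\nu(x)\d x+\int_{\partial D}\int_{\partial D}\bigl|\log\cos\alpha(x,y)\bigr|\,\omega(x,y)\d y\d x .
\end{equation}
Here $\nu$ is the curvature, $\alpha(x,y)\in[0,\pi/2]$ is the angle between the tangent lines at $x$ and $y$, and $\omega$ is the boundary Poisson kernel. The first term equals $-2\pi N$ and accounts for the spreading caused by convex walls. The second term, which may be infinite, accounts for the contraction at the end of each excursion.

\subsection{Obstacle shapes and bibliography review}\label{sub:biblio}

\step{Bounded domains.} For a bounded domain, under nondegeneracy assumptions on the curvature, $\Lambda>0$ implies that $|Z_t|$ decays exponentially \cite[Theorem~1.2]{BCJ}. Outside a small ball in a three-dimensional torus, the particles do not synchronize \cite{BCP}. Both results concern a compact state space and a nonzero exponent.

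\step{A single obstacle.} The exponent vanishes outside a disc and, by an argument due to Vir\'ag, outside an ellipse \cite[Propositions~2.3 and~2.4]{BCJ}. This led to two open problems.
\begin{itemize}
\item \cite[Conjecture~2.5]{BCJ}: if $N=1$, then $\Lambda(D)\ge0$, with equality only for discs and ellipses.
\item \cite[Problem~2.6]{BCJ}: if $K$ is a disc, does $|Z_t|\to0$ almost surely?
\end{itemize}
The second one also appears in Burdzy's list of open problems \cite{Bu}. We know of no earlier result that decides the convergence of $Z_t$ for any obstacle. Degree bounds for other conformally invariant energies on the circle were recently obtained in \cite{MMS}. We do not use them.

\step{Narrow holes.} Our method has parallels in Carillo's work on narrow escape \cite{Ca}. There, a \emph{quasi-mode} has a prescribed flux through a hole, balanced by a uniform source in the bulk, and the escape rate is read from the total flux. For tubes, that flux is bounded from below by an explicit \emph{trial flux}, following Prager and Synge \cite{PS}. We use similar devices. Our quasi-modes convert boundary terms into a bulk drift of known sign. Our trial flux is carried by excursions, and its sources are finitely many boundary points.

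\subsection{Contribution and outline of the paper}\label{sub:outline}
We settle both problems, and we decide the convergence of $Z_t$ for every $K$, with no assumption on the curvature. Table~\ref{tab} summarizes the results.

\begin{table}[h]
\centering\small
\begin{tabular}{lcl}
\toprule
Obstacle & $\Lambda(D)$ & Almost sure behavior of $|Z_t|$\\
\midrule
One disc or one ellipse & $0$ & $\liminf=0$, $\limsup=\infty$\\
Any other single obstacle & $>0$ & tends to $0$\\
$N\ge2$, critical (Definition~\ref{def:critical}) & $0$ & $\liminf=0$, $\limsup=\infty$\\
$N\ge2$, not critical (e.g.\ $N$ discs) & $>0$ & tends to $0$\\
\bottomrule
\end{tabular}
\caption{Behavior of the coupling started from $x\ne y$.}\label{tab}
\end{table}

The sign of $\Lambda(D)$ does not suffice for these conclusions. It only describes nearby particles, and it says nothing when it is zero. Moreover, for distant particles $Z$ resembles a planar random walk, which is on the border between recurrence and transience.

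Section~\ref{sec:notation} states the theorems and builds the quasi-modes. Section~\ref{sec:far} shows that distant particles always come back. Critical obstacles are treated in Section~\ref{sec:critical} and the others in Section~\ref{sec:noncritical}. Two technical lemmas are proved in Appendices~\ref{app:control} and~\ref{app:boundary}. Lyapunov functions with bounded correctors are classical, both for random walks \cite{MPW} and for two-point motions \cite{BS}; ours follow that pattern.

\section{Notation and detailed method}\label{sec:notation}

\subsection{Notation}
We identify $\mathbb C$ with $\mathbb R^2$ and assume that $0$ is interior to $K$. We orient $\partial D$ by the unit tangent $\tau=-in$, so that $D$ lies on the left, $\tau'=\nu n$ and $n'=-\nu\tau$. Constants $c,C>0$ may change from line to line.

\step{Harmonic functions.} A bounded harmonic function in $D$ is harmonic at $\infty$, so its gradient is $O(|x|^{-2})$. Dirichlet data in $C^{2,1/2}(\partial D)$ give a bounded harmonic function in $C^{2,1/2}(\overline D)$. So do Neumann data in $C^{1,1/2}(\partial D)$ with zero integral.

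Let $Pv$ be the bounded harmonic extension of $v$. The kernel $\omega$ is the normal derivative of the Poisson kernel. It is positive and symmetric, and $\omega(x,y)\sim(\pi|x-y|^2)^{-1}$ near the diagonal. For continuous $v$ with $v(y)=O(|x-y|^2)$,
\begin{equation}\label{eq:DtN}
\partial_nPv(x)=\int_{\partial D}v(y)\,\omega(x,y)\d y .
\end{equation}
The measure $\mu=\omega(x,y)\d x\d y$ is conformally invariant.

\step{The process.} The Skorokhod problem in $D$ has a unique solution for every continuous driving path. On compact time intervals, this solution depends continuously on the path and on the starting point \cite{LS,Sa}. The pair $(X,Y)$ is strong Markov, and the particles stay together if they meet. Each spends zero Lebesgue time on $\partial D$.

We use L\'evy's zero--one law in the following form. If $T_j\uparrow\infty$ are finite stopping times and $G\in\mathcal F_\infty$, then
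\begin{equation}\label{eq:Levy}
\mathbb P(G\mid\mathcal F_{T_j})\ge c>0\ \text{ for all }j\quad\Longrightarrow\quad\mathbb P(G)=1 .
\end{equation}

\subsection{Critical obstacles and main results}

\begin{defi}\label{def:critical}
The set $K$ is \emph{critical} if there is a bounded holomorphic function $b$ on $D$, continuous on $\overline D$, such that $b=\bar\tau^2$ on $\partial D$.
\end{defi}

\begin{thm}\label{thm:main}
Let $x\ne y$ in $\overline D$.
\begin{enumerate}
\item[(a)] If $K$ is not critical, then almost surely $|Z_t|\to0$. More precisely,
\[
\limsup_{t\to\infty}\frac{\log|Z_t|}{L^X_t}\le-\frac{\Lambda(D)}{|\partial D|}<0 .
\]
\item[(b)] If $K$ is critical, then almost surely $\liminf_{t\to\infty}|Z_t|=0$ and $\limsup_{t\to\infty}|Z_t|=\infty$.
\end{enumerate}
When $N=1$, the set $K$ is critical if and only if it is a disc or an ellipse.
\end{thm}

\begin{thm}\label{thm:Lambda}
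One has $\Lambda(D)\ge0$, with equality if and only if $K$ is critical.
\end{thm}

\subsection{From boundary fluxes to quasi-modes}
Since $D$ has infinite area, our source is a fixed density, whereas that of \cite{Ca} is uniform. Set
\[
\rho(x)=c_0|x|^{-3},\qquad\int_D\rho=1,\qquad\A_t=\int_0^t\rho(X_s)\d s .
\]

\begin{lem}\label{lem:qm}
For every $g\in C^{1,1/2}(\partial D)$ there is a bounded $\psi\in C^2(\overline D)$ such that
\[
\Delta\psi=-\Bigl(\int_{\partial D}g\Bigr)\rho\ \text{ in }D,\qquad\partial_n\psi=g\ \text{ on }\partial D,\qquad|\nabla\psi(x)|\le C|x|^{-2}.
\]
\end{lem}

\begin{proof}
The function $\psi_0=c_0|x|^{-1}$ satisfies $\Delta\psi_0=\rho$, and hence $\int_{\partial D}\partial_n\psi_0=-1$. Therefore $g+(\int g)\,\partial_n\psi_0$ has zero integral. It is the normal derivative of a bounded harmonic function $\psi_1$, and $\psi=\psi_1-(\int g)\psi_0$ has the required properties.
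\end{proof}

We call $\psi$ the \emph{quasi-mode with flux $g$}.

\begin{lem}\label{lem:clock}
Almost surely, $\A_\infty=\infty$ and $L^X_t/\A_t\to|\partial D|/2$.
\end{lem}

\begin{proof}
Fix a circle centered at $0$ and surrounding $K$, and a thin annulus in $D$ around that circle. By recurrence of planar Brownian motion, $X$ cannot stay outside the circle forever. So either it eventually stays inside, or it makes infinitely many sojourns in the annulus that start on the circle. These sojourns have independent, identically distributed durations. In both cases $\A_\infty=\infty$.

Let $\psi$ be the quasi-mode with flux $1$. It\^o's formula gives
\[
\psi(X_t)-\psi(x)=M_t+L^X_t-\tfrac12|\partial D|\,\A_t ,
\]
where $M$ is a martingale with $\langle M\rangle\le C\A$. Thus $M_t=o(\A_t)$, and $\psi$ is bounded.
\end{proof}

\section{Distant particles}\label{sec:far}
At the scale of a large distance $|Z|$, each particle sees $K$ as a narrow hole. We show that the displacements collected near this hole always bring the particles back.

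\begin{prop}\label{prop:rec}
For every $K$ and all $x,y\in\overline D$, almost surely $\liminf_{t\to\infty}|Z_t|=0$.
\end{prop}

\begin{proof}
Repeated indices are summed over $\{1,2\}$.

\step{Harmonic coordinates.} Let $\chi=(\chi_1,\chi_2)$ be bounded and harmonic, with $\partial_n\chi_i=-n_i$. Set $U=Z+\chi(X)-\chi(Y)$. Then $U-Z$ is bounded, and the local times cancel in It\^o's formula:
\[
\mathrm dU_i=\sigma_i\cdot\mathrm dB,\qquad\sigma_i=\nabla\chi_i(X)-\nabla\chi_i(Y).
\]
The matrix $\Sigma_{ij}=\int_D\nabla\chi_i\cdot\nabla\chi_j$ is positive definite. Indeed, if $e\cdot\chi$ is constant, then $e\cdot n\equiv0$, so $e=0$.

\step{The quasi-mode.} Let $\psi_{ij}$ be the quasi-mode with flux $\frac12\partial_n(\chi_i\chi_j)$. This flux has integral $-\Sigma_{ij}$. Hence $Q_{ij}=\psi_{ij}-\frac12\chi_i\chi_j$ is bounded and satisfies
\[
\Delta Q_{ij}=\Sigma_{ij}\rho-\nabla\chi_i\cdot\nabla\chi_j,\qquad\partial_nQ_{ij}=0,\qquad|\nabla Q_{ij}(x)|\le C|x|^{-2}.
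\]
For large $u\in\mathbb R^2$, let $r(u)=(u\cdot\Sigma^{-1}u)^{1/2}$ and $V=\log\log r$. Then
\[
\Sigma_{ij}\partial_{ij}V=-(r\log r)^{-2},\qquad|\nabla^kV(u)|\le C|u|^{-k}\quad(1\le k\le4).
\]
As long as $|U|$ is large, define
\[
\mathcal V=V(U)+\bigl(Q_{ij}(X)+Q_{ij}(Y)\bigr)\partial_{ij}V(U).
\]

\step{The drift.} The It\^o differential of $\mathcal V$ has no local time term. Its drift is
\begin{align*}
&-\frac{\rho(X)+\rho(Y)}{2\,(r(U)\log r(U))^2}-\nabla\chi_i(X)\cdot\nabla\chi_j(Y)\,\partial_{ij}V\\
&\quad+\bigl(\nabla Q_{ij}(X)+\nabla Q_{ij}(Y)\bigr)\cdot\sigma_k\,\partial_{ijk}V
+\tfrac12\bigl(Q_{ij}(X)+Q_{ij}(Y)\bigr)\,\sigma_k\cdot\sigma_l\,\partial_{ijkl}V .
\end{align*}
Let $r_-\le r_+$ be the two numbers $|X|$ and $|Y|$. We have $r_-\ge c$ and $r_+\ge|Z|/2\ge c|U|$. The second term is therefore bounded by
\[
Cr_-^{-2}r_+^{-2}|U|^{-2}\le Cr_-^{-3}|U|^{-3}.
\]
The last two terms are bounded by $Cr_-^{-4}|U|^{-3}$. So all three are $O\bigl((\rho(X)+\rho(Y))|U|^{-3}\bigr)$. Consequently there is $R_0$ such that, for $|U|\ge R_0$, we have $\mathcal V\ge0$ and the drift is at most
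\[
-c\,\rho(X)\,(|U|\log|U|)^{-2}.
\]

\step{Return to a compact set.} Let $T=\inf\{t:|U_t|\le R_0\}$, and suppose $|U_0|>R_0$. Up to time $T$, the process $\mathcal V$ minus its integrated drift is a nonnegative local martingale, so it converges. On $\{T=\infty\}$, it follows that $\mathcal V$ is bounded and that the drift is integrable. Then $U$ is bounded and $\A_\infty<\infty$, which contradicts Lemma~\ref{lem:clock}. Hence $T<\infty$ almost surely.

After time $T$, the vector $Z$ is constant until one particle hits $\partial D$, which happens in finite time. By the Markov property, there are thus $R_1$ and finite stopping times $T_j\uparrow\infty$ at which $(X,Y)$ belongs to the compact set
\[
\mathcal K=\{(x,y)\in\overline D^2:\ |x-y|\le R_1,\ x\in\partial D\text{ or }y\in\partial D\}.
\]

\step{Conclusion.} Fix $\varepsilon>0$ and let $G=\{|Z_t|<\varepsilon\text{ for some }t\}$. By Lemma~\ref{lem:control}, $\mathbb P_{x,y}(G)\ge c>0$ on $\mathcal K$. By \eqref{eq:Levy}, $G$ is almost sure from every starting point. It remains to apply this after each integer time.
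\end{proof}

\section{Critical obstacles}\label{sec:critical}

\subsection{A conformal martingale}
For the unit disc, the argument below rests on the fact that $\bar z+1/z$ is harmonic and has zero normal derivative on the unit circle.

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Since $b=P(\bar\tau^2)$, we have $b\in C^2(\overline D)$. As $b$ is not constant, $|b|<1$ in $D$. Along $\partial D$ we have $b\d z=\mathrm d\bar z$, so all periods of $b$ vanish. Let $S$ be a primitive of $b$, and set $f(z)=\bar z+S(z)$. The function $f$ is harmonic and Lipschitz on $\overline D$. Since $n=i\tau$,
\[
\partial_nf=\bar n+bn=\bar n\,(1+\bar\tau^2n^2)=0 .
\]

\step{Time change.} By It\^o's formula, $\mathrm df(X)=\mathrm d\bar B+b(X)\d B$, and likewise for $Y$. Hence $W=f(X)-f(Y)$ satisfies
\[
\mathrm dW=\bigl(b(X)-b(Y)\bigr)\d B,\qquad|W|\le C|Z| .
\]
Thus $W$ is a conformal local martingale. By \cite[Chapter~V, \S2]{RY}, there is a planar Brownian motion $\widetilde B$, possibly on a larger probability space, such that
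\[
W_t=W_0+\widetilde B_{H_t},\qquad H_t=\int_0^t|b(X_s)-b(Y_s)|^2\d s .
\]

\step{The clock is positive.} Suppose that $H_\infty=0$, so that $b(X_t)=b(Y_t)$ for all $t$. Since $x\ne y$, there is a time interval on which both particles lie in $D$ and $Z$ is a constant $z\ne0$. The path $X$ is not constant on this interval. By the identity theorem, $b(\zeta)=b(\zeta-z)$ on a component $O$ of $D\cap(D+z)$.

If $\zeta\in\partial O$, one of the points $\zeta$ and $\zeta-z$ lies on $\partial D$. Then $|b|=1$ at both points, so both lie on $\partial D$. Hence $O$ is open and closed in each of the connected sets $D$ and $D+z$. This gives $D=D+z$, which is absurd. So $H_\infty>0$ almost surely.

\step{The clock is infinite.} Almost surely, $W_0+\widetilde B_s\ne0$ for all $s>0$. On $\{H_\infty<\infty\}$, the process $W$ therefore converges to a nonzero limit. But Proposition~\ref{prop:rec} gives $\liminf|Z_t|=0$, and so $\liminf|W_t|=0$. Hence $H_\infty=\infty$ almost surely. It follows that $\limsup|W_t|=\infty$, and therefore $\limsup|Z_t|=\infty$.
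\end{proof}

\subsection{The shape of critical obstacles}

\begin{prop}\label{prop:ellipse}
If $N=1$, then $K$ is critical if and only if it is a disc or an ellipse.
\end{prop}

\begin{proof}
Let $\phi$ map $\{|\zeta|>1\}$ conformally onto $D$, with $\phi(\infty)=\infty$. On the unit circle,
\[
\bar\tau^2\circ\phi=-\zeta^{-2}\,\overline{\phi'}/\phi' .
\]
If $K$ is critical, then $\zeta^2\,(b\circ\phi)\,\phi'=-\overline{\phi'}$ there. The left side has only Fourier frequencies $\le2$, and the right side only frequencies $\ge0$. So $\phi'=a_0+a_1\zeta^{-1}+a_2\zeta^{-2}$, and $a_1=0$ because $\phi$ is single valued. Thus $\partial D$ is a circle or an ellipse.

Conversely, up to a similarity, discs and ellipses correspond to $\phi=\zeta+c/\zeta$ with $0\le c<1$. Then $\bar\tau^2\circ\phi=(c-\zeta^{-2})/(1-c\zeta^{-2})$, which is bounded and holomorphic for $|\zeta|>1$.
\end{proof}

\begin{rema}
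A union of $N\ge2$ discs is never critical. If the first disc has center $z_1$ and radius $r_1$, then $b$ would have to be $-r_1^2(z-z_1)^{-2}$, whose modulus is less than $1$ on the other circles.

Critical sets nevertheless exist for every $N$. Let $p_1$ and $p_2$ be the horizontal and vertical slit maps of a smooth $N$-connected domain containing $\infty$, normalized as $z+O(1/z)$. Schiffer \cite{Sc} showed that $\phi=(p_1+p_2)/2$ is univalent, and that its image is bounded by $N$ analytic convex curves. On each boundary component, $\bar\phi-(p_1-p_2)/2$ is constant. Hence the derivative of $\frac12(p_1-p_2)\circ\phi^{-1}$ can serve as $b$. Such curves are known in elasticity as equal-strength contours \cite{Ch}.
\end{rema}

\section{Non-critical obstacles}\label{sec:noncritical}
We prove Theorem~\ref{thm:Lambda} in Sections~\ref{sub:flux} and~\ref{sub:equality}, and deduce Theorem~\ref{thm:main}(a) in Section~\ref{sub:contraction}.

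\subsection{Definition of the trial flux}\label{sub:flux}
Define $\Theta\colon\partial D\to\mathbb R/2\pi\mathbb Z$ by $e^{i\Theta}=\bar\tau^2$. Since $\Theta'=-2\nu$, its total degree is $2N$. Moreover $\Lambda(D)=I-2\pi N$, where
\[
I=\iint-\log\Bigl|\cos\frac{\Theta(x)-\Theta(y)}2\Bigr|\d\mu .
\]
For $a\in\mathbb R/2\pi\mathbb Z$ and $t\in(0,\pi)$, let $E_1,\dots,E_4$ be the preimages under $\Theta$ of the open arcs
\[
(a,a+t),\quad(a+t,a+\pi),\quad(a+\pi,a+\pi+t),\quad(a+\pi+t,a+2\pi).
\]
We call $(a,t)$ \emph{regular} if the four endpoints are regular values of $\Theta$. By Sard's theorem, almost every pair is regular. Set
\[
p=\sin^2\tfrac t2,\qquad q=\cos^2\tfrac t2,\qquad\kappa=q/p,\qquad h=-p\log p-q\log q .
\]

\begin{prop}\label{prop:flux}
For every regular pair $(a,t)$,
\begin{equation}\label{eq:four}
q\,\mu(E_1\times E_3)+p\,\mu(E_2\times E_4)\ge\frac{2Nh}{\pi}.
\end{equation}
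\end{prop}

\begin{proof}
The left side is the capacity of a cut. We construct a flow that respects the capacities and has total strength $2Nh/\pi$. Let $E_+=\Theta^{-1}(a,a+\pi)$ and $E_-=\Theta^{-1}(a+\pi,a+2\pi)$. These sets meet along the finite set of \emph{junctions} $\mathcal J=\Theta^{-1}\{a,a+\pi\}$.

\step{Lifting to the disc.} Let $\varpi\colon\mathbb D\to D\cup\{\infty\}$ be the universal covering map, and let $\Gamma$ be its deck group. If $N=1$, then $\Gamma$ is trivial and $\varpi$ is a Riemann map. In general, $\varpi$ extends to a covering of $\partial D$ by an open set $\T\subset\partial\mathbb D$ of full measure, and $(Pv)\circ\varpi$ is the Poisson integral of $v\circ\varpi$ \cite[Chapter~2]{Fi}. We use the same letters for sets and functions on $\partial D$ and for their lifts to $\T$.

Let $k(\xi,\zeta)=(\pi|\xi-\zeta|^2)^{-1}$, and let $\mathfrak F\subset\T$ be a fundamental domain. The measure $k\d\xi\d\zeta$ is M\"obius invariant. So, for $G$ invariant under the diagonal action of $\Gamma$, and nonnegative or integrable, we may define
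\[
[G]=\iint_{\mathfrak F\times\T}G\,k\d\xi\d\zeta=\iint_{\T\times\mathfrak F}G\,k\d\xi\d\zeta .
\]
If $G$ is lifted from $\partial D\times\partial D$, then $[G]=\int G\d\mu$. If $G(\xi,\zeta)=\sum_{\gamma}G_0(\gamma\xi,\gamma\zeta)$ with $G_0k$ integrable, then $[G]=\iint_{\T\times\T}G_0k$.

\step{The flux.} Let $R=R_a$ be a holomorphic map from $\mathbb D$ to the upper half-plane whose argument is the Poisson integral of $\pi\mathbf 1_{E_-}$. It is unique up to a positive factor, so $R\circ\gamma=c_\gamma R$ with $c_\gamma>0$.

By reflection, $R$ is meromorphic across $\T$. It is positive on $E_+$, negative on $E_-$, and has positive tangential derivative $R'$ on both. It has a simple zero where the boundary passes from $E_-$ to $E_+$, and a simple pole where it passes from $E_+$ to $E_-$. For $(\xi,\zeta)\in E_+\times E_-$, set
\[
m(\xi,\zeta)=\begin{cases}q&\text{if }|R(\zeta)|>\kappa R(\xi),\\-p&\text{otherwise,}\end{cases}
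\]
and set $m=0$ elsewhere. Only a ratio of values of $R$ appears, so $m$ is $\Gamma$-invariant.

\step{The flux is divergence free.} We claim that
\begin{equation}\label{eq:div}
\int_{E_-}m\,k\d\zeta=0\quad(\xi\in E_+),\qquad\int_{E_+}m\,k\d\xi=0\quad(\zeta\in E_-).
\end{equation}
Fix $\xi\in E_+$ and let $r=R(\xi)$. Let $w$ be the bounded harmonic function in the upper half-plane with boundary values $q$ on $(-\infty,-\kappa r)$, $-p$ on $(-\kappa r,0)$, and $0$ on $(0,\infty)$. Then $w\circ R$ is the Poisson integral of $m(\xi,\cdot)$. Computing its inward normal derivative at $\xi$ in two ways gives
\[
\int_{E_-}m\,k\d\zeta=\frac{R'(\xi)}\pi\Bigl(q\int_{\kappa r}^\infty\frac{\mathrm ds}{(r+s)^2}-p\int_0^{\kappa r}\frac{\mathrm ds}{(r+s)^2}\Bigr)=\frac{R'(\xi)}{\pi r}(qp-pq)=0 .
\]
Exchanging $E_+$ and $E_-$ and replacing $R$ by $-1/R$ only exchanges the two arguments of $m$. This symmetry gives the second identity.

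\step{The sources.} Let $v$ be a bounded Borel function on $\partial D$ that is constant near each junction. Set
\[
\mathfrak l(v)=\bigl[m(\xi,\zeta)\,(v(\zeta)-v(\xi))\bigr].
\]
This integral converges absolutely, because points $x\in E_+$ and $y\in E_-$ of $\partial D$ with $v(x)\ne v(y)$ are at a distance bounded below. If $v$ vanishes near $\mathcal J$, the two terms converge separately, and they vanish by \eqref{eq:div}. Hence
\[
\mathfrak l(v)=\sum_{j\in\mathcal J}v(j)\,\mathfrak l_j,\qquad
\mathfrak l_j=\iint_{\T\times\T}m\,\bigl(\mathbf 1_O(\zeta)-\mathbf 1_O(\xi)\bigr)\,k\d\xi\d\zeta ,
\]
where $O\subset\T$ is any small arc around one lift of $j$.

Suppose that this lift is a zero of $R$. Map $\mathbb D$ to the upper half-plane by a M\"obius map, so that the lift is $0$ and $R(s)=s+O(s^2)$. Take $O=(-\kappa\varepsilon,\varepsilon)$. The pairs with one point outside a fixed neighborhood of $0$ contribute at most $C\varepsilon$. In the remaining integral, dilate by $1/\varepsilon$ and let $\varepsilon\to0$. Dominated convergence gives
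\[
\mathfrak l_j=-\frac p\pi\int_1^\infty\!\!\int_0^\kappa\frac{\mathrm ds\d\xi}{(\xi+s)^2}-\frac q\pi\int_0^1\!\!\int_\kappa^\infty\frac{\mathrm ds\d\xi}{(\xi+s)^2}=\frac{p\log p+q\log q}\pi=-\frac h\pi .
\]
By the symmetry used above, $\mathfrak l_j=h/\pi$ at a pole.

\step{Conclusion.} Let $v$ be the indicator of $\Theta^{-1}(a+t,a+t+\pi)$. It equals $1$ at the junctions where $\Theta=a+\pi$, and $0$ at the others. A junction where $\Theta=a+\pi$ is a pole if $\Theta'>0$ and a zero if $\Theta'<0$. Since $\Theta$ has degree $2N$, we obtain
\begin{equation}\label{eq:pairing}
\frac{2Nh}\pi=\mathfrak l(v)=[m\,\mathbf 1_{E_1\times E_3}]-[m\,\mathbf 1_{E_2\times E_4}].
\end{equation}
The bounds $-p\le m\le q$ give \eqref{eq:four}.
\end{proof}

\subsection{The exponent and the equality case}\label{sub:equality}

\begin{proof}[Proof of Theorem~\ref{thm:Lambda}]
\step{Lower bound.} Let $\theta\in[0,\pi]$ be the distance between $\Theta(x)$ and $\Theta(y)$ on the circle. For fixed $t$, the set of $a$ such that $(x,y)\in E_1\times E_3$ has measure $(t+\theta-\pi)_+$. Taylor's formula gives
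\[
-\log\cos\frac\theta2=\int_0^\pi(t+\theta-\pi)_+\frac{\mathrm dt}{4p}.
\]
Hence $I=\iint(4p)^{-1}\mu(E_1\times E_3)\d a\d t$. We average this formula with the one obtained by the substitution $(a,t)\mapsto(a+t,\pi-t)$, and apply Proposition~\ref{prop:flux}:
\begin{align*}
I&=\frac18\int_0^\pi\!\!\int_0^{2\pi}\frac{q\,\mu(E_1\times E_3)+p\,\mu(E_2\times E_4)}{pq}\d a\d t\\
&\ge\frac N2\int_0^\pi\Bigl(\frac{-\log q}p+\frac{-\log p}q\Bigr)\d t=2\pi N .
\end{align*}
The last step uses $\int_0^{\pi/2}(-\log\cos s)\sin^{-2}s\d s=\pi/2$, which follows by integration by parts. Thus $\Lambda(D)\ge0$.

Call a regular pair \emph{tight} if \eqref{eq:four} is an equality. Then $\Lambda(D)=0$ if and only if almost every pair is tight. By \eqref{eq:pairing} and the continuity of $R$, a regular pair is tight if and only if
\begin{equation}\label{eq:tight}
|R(\zeta)|\ge\kappa R(\xi)\ \text{ on }E_1\times E_3,\qquad|R(\zeta)|\le\kappa R(\xi)\ \text{ on }E_2\times E_4 .
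\end{equation}

\step{Critical sets have zero exponent.} If $K$ is critical, we may take $R_a=i(e^{ia}-b)/(e^{ia}+b)$. Its boundary values are $\tan\frac{\Theta-a}2$, and \eqref{eq:tight} holds for every regular pair.

\step{Structure of a tight pair.} Let $(a,t)$ be tight. The sets $E_i$ are nonempty, and their lifts are $\Gamma$-invariant. Replacing $\zeta$ by $\gamma^j\zeta$ in \eqref{eq:tight}, for all $j\in\mathbb Z$, shows that $c_\gamma=1$. So $R_a$ is a function on $D\cup\{\infty\}$.

Every point where $\Theta=a+t$ lies in $\overline{E_1}\cap\overline{E_2}$. Every point where $\Theta=a+t+\pi$ lies in $\overline{E_3}\cap\overline{E_4}$. By \eqref{eq:tight}, $R_a$ equals a constant $r>0$ at the former points and $-\kappa r$ at the latter. Using \eqref{eq:tight} again, together with $R_a'>0$, we get
\begin{equation}\label{eq:levels}
\begin{aligned}
E_1&=\{0<R_a<r\},&E_2&=\{r<R_a<\infty\},\\
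E_3&=\{-\infty<R_a<-\kappa r\},&E_4&=\{-\kappa r<R_a<0\}.
\end{aligned}
\end{equation}

\step{Zero exponent implies criticality.} Suppose that $\Lambda(D)=0$. Fix $a$ such that $(a,t)$ is tight for almost every $t$. Write $r=\varrho(t)\tan\frac t2$, so that $\kappa r=\varrho(t)\cot\frac t2$. For almost all $0<s<t<\pi$, the three pairs $(a,s)$, $(a,t)$ and $(a+s,t-s)$ are tight. Let $u=\tan\frac s2$ and $w=\tan\frac t2$. On the level sets $\Theta=a+s,\ a+t,\ a+s+\pi,\ a+t+\pi$, the function $R_a$ takes the values
\[
x_1=\varrho(s)u,\qquad x_2=\varrho(t)w,\qquad x_3=-\varrho(s)/u,\qquad x_4=-\varrho(t)/w .
\]
By \eqref{eq:levels} for $(a,s)$, we may take $R_{a+s}=(R_a-x_1)/(R_a-x_3)$. Tightness of $(a+s,t-s)$ then gives
\[
\frac{x_4-x_1}{x_4-x_3}=-\cot^2\Bigl(\frac{t-s}2\Bigr)\,\frac{x_2-x_1}{x_2-x_3}.
\]
This prescribes the cross-ratio of the four points, and the prescribed value is the one obtained when $\varrho(s)=\varrho(t)$. With $\sigma=\varrho(t)/\varrho(s)>0$, a direct computation gives
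\[
\frac{(x_2-x_1)(x_4-x_3)}{(x_1-x_3)(x_2-x_4)}=\frac{w/u+u/w-\sigma-1/\sigma}{(u+1/u)(w+1/w)} .
\]
Hence $\sigma+1/\sigma=2$, that is, $\sigma=1$.

So $\varrho$ is almost everywhere constant. Since \eqref{eq:levels} holds for almost every $t$, we have $R_a=\varrho\tan\frac{\Theta-a}2$ on $\partial D$. The function $b=e^{ia}(\varrho+iR_a)/(\varrho-iR_a)$ is bounded and holomorphic in $D$, and it equals $e^{i\Theta}=\bar\tau^2$ on $\partial D$.
\end{proof}

\subsection{The quasi-mode near the diagonal}\label{sub:contraction}
Fix $\eta\in(0,1)$. For $z\ne0$, let $F(\cdot,z)$ be the bounded harmonic function in $D$ with boundary values
\[
F(x,z)=\tfrac12\log\bigl((z\cdot\tau(x))^2+\eta\,(z\cdot n(x))^2\bigr),\qquad x\in\partial D .
\]
It is even in $z$, and $F(x,z)=\log|z|+F(x,z/|z|)$. It depends smoothly on $z$, with values in $C^{2,1/2}(\overline D)$. In particular, $F-\log|z|$ is bounded, and $|\nabla_xF|\le C|x|^{-2}$ uniformly in $z$.

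The process $Z$ has finite variation. So, as long as $Z\ne0$,
\begin{equation}\label{eq:ito}
\mathrm dF(X,Z)=\nabla_xF(X,Z)\cdot\mathrm dB+\beta_1(X,Y)\d L^X+\beta_2(X,Y)\d L^Y ,
\end{equation}
where, with $z=x-y$,
\[
\beta_1(x,y)=\partial_nF(x,z)+\nabla_zF(x,z)\cdot n(x),\qquad\beta_2(x,y)=-\nabla_zF(x,z)\cdot n(y).
\]
Define two fluxes in $C^{1,1/2}(\partial D)$ by
\[
g_1(x)=-\partial_nF(x,z)\big|_{z=\tau(x)}+\frac\eta2\,\nu(x),\qquad g_2(x)=\Bigl(1-\frac\eta2\Bigr)\nu(x).
\]
By \eqref{eq:DtN} and monotone convergence,
\begin{equation}\label{eq:total}
\int_{\partial D}(g_1+g_2)=\int_{\partial D}\nu-\frac12\iint\log(\cos^2\alpha+\eta\sin^2\alpha)\d\mu\ \xrightarrow[\eta\to0]{}\ \Lambda(D).
\end{equation}

\begin{prop}\label{prop:local}
Let $0<\lambda<\Lambda(D)/2$. There is $\varepsilon_1>0$ such that, whenever $|x-y|\le\varepsilon_1$,
\[
\mathbb P_{x,y}\bigl(|Z_t|\le e^{-\lambda\A_t}\text{ for all }t\ge0\bigr)\ge\tfrac12 .
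\]
\end{prop}

\begin{proof}
By \eqref{eq:total}, we can choose $\eta$ and $\delta>0$ such that the total fluxes $\Phi_j=\int_{\partial D}(g_j-\delta)$ satisfy $\Phi_1+\Phi_2>2\lambda+4\delta$. Let $\psi_j$ be the quasi-mode with flux $g_j-\delta$, and set
\[
\Psi=F(X,Z)+\psi_1(X)+\psi_2(Y).
\]
Then $\Psi-\log|Z|$ is bounded.

\step{Drift.} Lemma~\ref{lem:boundary} gives $\varepsilon_0\in(0,1)$ such that $\beta_1\le\delta-g_1(X)$ and $\beta_2\le\delta-g_2(Y)$ whenever the relevant particle is on $\partial D$ and $0<|Z|\le\varepsilon_0$. By \eqref{eq:ito}, the local time terms in $\mathrm d\Psi$ are then nonpositive. The $\mathrm dt$ term is $-\frac12(\Phi_1\rho(X)+\Phi_2\rho(Y))$.

The ratio $\rho(Y)/\rho(X)$ tends to $1$ uniformly as $Z\to0$. After decreasing $\varepsilon_0$, we therefore have, until $|Z|$ leaves $(0,\varepsilon_0)$,
\[
\Psi_t\le\Psi_0+M_t-(\lambda+\delta)\A_t .
\]
Here $M$ is a martingale, stopped at that exit time, with $\langle M\rangle\le C_1\A$.

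\step{Fluctuations.} Let $\vartheta=2\delta/C_1$. The positive local martingale $\exp(\vartheta M-\frac12\vartheta^2\langle M\rangle)$ dominates $\exp(\vartheta(M-\delta\A))$. So, with probability at least $1/2$, we have $M_t-\delta\A_t\le\vartheta^{-1}\log2$ for all $t$. On this event, until $|Z|$ leaves $(0,\varepsilon_0)$,
\[
\log|Z_t|\le\log|Z_0|+C_2-\lambda\A_t .
\]
Take $\varepsilon_1=\varepsilon_0e^{-C_2-1}$. Then $|Z|$ never reaches $\varepsilon_0$. If it reaches $0$, it stays there. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
By Theorem~\ref{thm:Lambda}, $\Lambda(D)>0$. Fix $0<\lambda<\Lambda(D)/2$ and let
\[
G=\Bigl\{\limsup_{t\to\infty}\A_t^{-1}\log|Z_t|\le-\lambda\Bigr\}.
\]
Since $\A_\infty=\infty$, this event is invariant under time shifts. By Proposition~\ref{prop:rec}, there are finite stopping times $T_j\uparrow\infty$ with $|Z_{T_j}|\le\varepsilon_1$. Proposition~\ref{prop:local} gives $\mathbb P(G\mid\mathcal F_{T_j})\ge1/2$, so $\mathbb P(G)=1$ by \eqref{eq:Levy}. Now let $\lambda\uparrow\Lambda(D)/2$ and apply Lemma~\ref{lem:clock}.
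\end{proof}

Together with Section~\ref{sec:critical}, this completes the proof of Theorem~\ref{thm:main}.

\appendix

\section{On steering the two particles together}\label{app:control}
The bounded analogue of the next lemma is contained in \cite[Lemma~3.1]{BCJ}. Outside an obstacle the construction is shorter.

\begin{lem}\label{lem:control}
For every $\varepsilon>0$, the probability $\mathbb P_{x,y}(|Z_t|<\varepsilon\text{ for some }t)$ is bounded below by a positive constant on each compact subset of $\overline D^2$.
\end{lem}

\begin{proof}
We first construct a deterministic driving path that makes the two particles meet. Note that either particle can be led along any path in $\overline D$, by using the increments of that path as the driver.

Let $\mathcal B$ be a closed disc containing $K$. There is $C_0$ such that each point of $\overline D\cap\mathcal B$ can be joined to the complement of $\mathcal B$ by a path in $\overline D$ of length at most $C_0$. Lead $X$ to a distance greater than $C_0$ from $\mathcal B$. If $Y$ is then in $\mathcal B$, lead it out along such a path. Both particles are now outside $\mathcal B$.

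Let $z=X-Y$. If $z=0$, we are done. Otherwise let $e=z/|z|$, and let $x_*\in K$ minimize $x\cdot e$, so that $n(x_*)=-e$. The complement of $\mathcal B\cup(\mathcal B+z)$ is connected. It contains $X$, and it contains $x_*-se$ for large $s$. Lead $X$ to $x_*-se$ inside this set; no reflection occurs. Finally, use the driver $u\mapsto ue$ for $0\le u\le s+|z|$. The particle $X$ reaches $x_*$ at $u=s$ and stays there. The particle $Y$ moves freely and reaches $x_*$ at $u=s+|z|$.

By continuity of the Skorokhod map, the set of triples $(x,y,\text{driver})$ for which $|Z_t|<\varepsilon$ at some time is open. Wiener measure has full support, so the probability in the statement is positive. By Fatou's lemma it is also lower semicontinuous in $(x,y)$, which gives the result.
\end{proof}

\section{Computation of the boundary terms}\label{app:boundary}
We use the notation of Section~\ref{sub:contraction}.

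\begin{lem}\label{lem:boundary}
For every $\delta>0$ there is $\varepsilon_0>0$ such that, for $x,y\in\overline D$ with $0<|x-y|\le\varepsilon_0$,
\[
\beta_1(x,y)\le\delta-g_1(x)\ \text{ if }x\in\partial D,\qquad\beta_2(x,y)\le\delta-g_2(y)\ \text{ if }y\in\partial D .
\]
\end{lem}

\begin{proof}
By compactness, it suffices to consider a sequence of pairs along which $x,y\to\xi\in\partial D$ and $z/|z|\to e$, where $z=x-y$. We must show that $\limsup\beta_j\le-g_j(\xi)$.

For $\zeta\in\partial D$, with $\tau$ and $n$ evaluated at $\zeta$,
\begin{equation}\label{eq:gradz}
\nabla_zF(\zeta,z)=\frac{(z\cdot\tau)\tau+\eta\,(z\cdot n)n}{(z\cdot\tau)^2+\eta\,(z\cdot n)^2}.
\end{equation}
Moreover, if $\zeta+v\in\overline D$ and $v$ is small, the local graph of $\partial D$ gives
\begin{equation}\label{eq:graph}
v\cdot n\ge\tfrac12\nu(\zeta)(v\cdot\tau)^2-C|v|^3 .
\end{equation}

\step{The first term.} Here $x\in\partial D$. Apply \eqref{eq:graph} with $\zeta=x$ and $v=-z$. If $e\ne\pm\tau(\xi)$, then eventually $z\cdot n(x)\le-c|z|$, so $\nabla_zF(x,z)\cdot n(x)\to-\infty$. As $\partial_nF$ is bounded, $\beta_1\to-\infty$.

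If $e=\pm\tau(\xi)$, then \eqref{eq:gradz} and \eqref{eq:graph} give
\[
\limsup\nabla_zF(x,z)\cdot n(x)\le-\tfrac\eta2\nu(\xi).
\]
Also $\partial_nF(x,z)\to\partial_nF(\xi,\tau(\xi))$. Hence $\limsup\beta_1\le-g_1(\xi)$.

\step{The second term.} Here $y\in\partial D$, and we write
\[
\beta_2=-\nabla_zF(y,z)\cdot n(y)-\bigl(\nabla_zF(y+z,z)-\nabla_zF(y,z)\bigr)\cdot n(y).
\]
The function $\nabla_zF$ is homogeneous of degree $-1$ in $z$, and it is $C^2$ in its first variable up to the boundary. So the difference in parentheses converges to $(e\cdot\nabla_x)\nabla_zF(\xi,e)$.

Apply \eqref{eq:graph} with $\zeta=y$ and $v=z$. If $e\ne\pm\tau(\xi)$, the first term of $\beta_2$ tends to $-\infty$. If $e=\pm\tau(\xi)$, its upper limit is at most $-\frac\eta2\nu(\xi)$. In that case the derivative $e\cdot\nabla_x$ is tangential, so it can be computed from \eqref{eq:gradz}. Using $\tau'=\nu n$ and $n'=-\nu\tau$, we find for both signs
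\[
(e\cdot\nabla_x)\nabla_zF(\xi,e)=(1-\eta)\,\nu(\xi)\,n(\xi).
\]
Therefore $\limsup\beta_2\le-\frac\eta2\nu(\xi)-(1-\eta)\nu(\xi)=-g_2(\xi)$.
\end{proof}

\end{document}
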